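# Iterative Multi-User Detection without Loss Accumulation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that an iterative multi-user receiver can approach the capacity of the Gaussian multiple access channel with the optimal scaling exponent, uniformly in the number of users. Fix the total signal-to-noise ratio and $\delta>0$. For any number $K$ of users up to order $n/\log n$, there are codes of length $n$ whose total payload is within $n^{1/2+\delta}$ nats of the sum capacity. All messages are decoded correctly, in polynomial time, with probability $1-1/n$. Every code loses at least order $\sqrt n$ nats, and time division among equal users loses at least order $\sqrt{Kn}$. The result extends to the dominant face of the capacity region, apart from an arbitrarily thin margin. The Gaussian approximation and the existence of matched codes are both proved rather than assumed.

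## I. Introduction

Let $K$ users share $n$ uses of the real Gaussian multiple access channel (MAC)
$$y=\sum_{k=1}^K c_k+z,\qquad \|c_k\|^2\le nP_k,\qquad z\sim\mathcal N(0,I_n).$$
The messages are independent and uniform, and an error occurs if any of them is decoded wrongly. Put $P=\sum_kP_k$ and $C(x)=\frac12\log(1+x)$. The *backoff* of a code is $nC(P)$ minus the total number of nats sent. For fixed $K$, joint decoding has a backoff of order $\sqrt n$ [2], [3], but its cost is exponential in $n$.

Time sharing and rate splitting [4] reduce the problem to single-user decoding. Each user then pays its own finite-length penalty, and the penalties add up. This matters most when there are many users with short packets [5], [6].

Wang, Liang, Ping and ten Brink [1] proposed iterative soft cancellation as the remedy. They showed that the sum rate of such a receiver is a path-independent integral equal to $C(P)$. Their argument assumes Gaussian messages and perfectly matched codes, and it involves no block length. It therefore leaves open whether the accumulation of losses can actually be avoided.

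Later work on iterative receivers is also asymptotic. It includes spatially coupled codes for many users [7] and sparse regression codes for the multi-antenna MAC [8]. Even for one user, the proved gaps to capacity of efficiently decoded sparse superposition codes decay at best like an inverse power of $\log n$ [9]–[11], and [10] asks whether spatial coupling does better. Polar codes reach backoff $n^{1/2+\delta}$ on binary symmetric channels [12], and a larger power of $n$ on the Gaussian channel [13]. Using such a code for each user multiplies the loss by a power of $K$.

To our knowledge, no efficient scheme was known with backoff $n^{1/2+\delta}$ uniformly in $K$. We give one. Our results are as follows.

- We give an elementary signal estimator (ESE) for which the Gaussian approximation holds over $\sqrt n$ iterations, to accuracy about $n^{-1/2}$ (Theorem 1). No stability assumption is needed. This is essential, because matched transfer curves have no stability margin. For other non-asymptotic analyses of message passing, see [10], [14].
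- We match the transfer curves to accuracy $n^{-2}$ on a short coupled chain whose blocks first grow and then shrink exponentially (Lemma 2).
- The resulting backoff is $n^{1/2+\delta}$ for all $K$ and all powers $P_k\ge c\log n/n$ (Theorems 2 and 3). The exponent $1/2$ is optimal (Theorem 4).

Several ingredients are borrowed. The codes are sparse superposition codes [9] with spatial coupling [11], [15], and other non-uniform couplings appear in [16]. Weighted combinations of orthogonalized statistics come from [9], [17], and Gaussian conditioning from [18]. Our dyadic dither is the binary tree mechanism of differential privacy [19], used here to control adaptivity in the spirit of [20]. The rate is computed by the area argument of [1], [21].

Section II describes the receiver. Section III derives the achievable rates and the converse, and Section IV concludes. The longer proofs are in the appendices. Throughout, $n$ is large, and constants never depend on $K$ or on the individual powers. Complexity is counted in real operations, including $\exp$ and square roots.

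## II. Iterative Receiver

Each message consists of one or more *sections*. Section $j$ is a uniformly random standard basis vector $x_j\in\mathbb R^{M_j}$, and $x$ is the concatenation of all sections. The frame is cut into $B$ blocks of lengths $n_r$, with $\sum_r n_r\le n$. Block $r$ receives
$$y_r=A_rD_rx+z_r .$$
Here $A_r$ has independent $\mathcal N(0,1/n_r)$ entries. The diagonal matrix $D_r$ multiplies section $j$ by $\sqrt{E_{jr}}$, where $E_{jr}$ is the energy of section $j$ in block $r$.

In iteration $t$ the ESE outputs a vector $\hat Y^t$, and the decoders (DECs) return an estimate $\hat x^t$.

### A. DEC functions

Let $\operatorname{dec}$ apply the softmax to each section. The DECs compute $\hat x^t=\operatorname{dec}(\hat Y^t)$. The final decision is the largest coordinate in each section.

For a section of size $M$ observed as $\rho x_j+\sqrt\rho\,z$, the softmax is the posterior mean. Let $\psi_M(\rho)$ be its mean-square error. This function is nonincreasing and 1-Lipschitz, and the I-MMSE relation [21] gives
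$$\int_0^\infty\psi_M(\rho)\,d\rho=2\log M. \tag{1}$$

**Lemma 1.** For each $\omega\in(0,1)$ there is $c>0$ such that the following hold for large $M$, with $L=\log M$.

- If $\rho\le2Le^{-\omega}$, then $\psi_M(\rho)\ge1-M^{-c}$.
- If $\rho\ge2Le^{\omega}$, then $\psi_M(\rho)\le M^{-c}$. Moreover, with probability at least $1-M^{-c}$ the true coordinate of the observation exceeds all others by $cL$.

*Proof.* Divide the observation by $\sqrt\rho$. By Gaussian tail bounds, the following statements fail with probability $M^{-\Omega(1)}$. In the second case, the true coordinate exceeds $\sqrt{2L}e^{\omega/3}$ and all others are below $\sqrt{2L}e^{\omega/4}$. In the first case, the true coordinate is below $\sqrt{2L}e^{-\omega/4}$ and $M^{\Omega(1)}$ others are above that level. Finally, $1-\psi_M$ is the expected posterior probability of the true coordinate. ∎

### B. ESE functions

Let $c_*$ be a large absolute constant, and put
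$$Q=(B\log n)^{c_*},\qquad \sigma^2=Q\sqrt n,\qquad \tau=Q\sigma^2 .$$
We describe one block. Drop the index $r$, and write $m=n_r$ and $T=\lceil3Pm/\tau\rceil$.

*Extension.* The receiver appends $1+T$ Gaussian columns of its own to $A$, forming $\tilde A$. It adds $\sigma$ times the first new column to $y$, and obtains
$$\tilde y=\tilde A\tilde x+z,\qquad \tilde x=(Dx,\sigma,0).$$
A vector $o$ in the extended space has a signal part $o'$, a pilot coordinate $o^{(0)}$, and dither coordinates $o^{(1)},\dots,o^{(T)}$.

*Cancellation.* Put $\mu_0=0$. Suppose that the block has made $i-1$ updates and that iteration $t$ gives $\|D\hat x^t-\mu_{i-1}\|^2\ge\tau$. The block then makes update $i$:
$$\mu_i=D\hat x^t,\qquad \Delta_i=\mu_i-\mu_{i^-},\qquad q_i=(\Delta_i,0,\sigma\mathbf e_i).$$
Here $i^-$ is $i$ minus the largest power of two dividing $i$.

Apply Gram–Schmidt to $q_1,q_2,\dots$ to get $v_1,v_2,\dots$. Apply it to $\tilde y,-\tilde Av_1,-\tilde Av_2,\dots$ to get $u_0,u_1,\dots$. Let $\Pi_i$ project onto the orthogonal complement of $v_1,\dots,v_i$. For $i\ge0$ compute
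$$o_i=\sqrt m\,\Pi_i\tilde A^{\mathsf T}u_i,\qquad \hat o_i=o_i'-\frac1\sigma\sum_{l=1}^i o_i^{(l)}\Delta_l,\qquad \pi_i=\frac{o_i^{(0)}}{\sigma}.$$
We call $o_i$ a *response*. The projection $\Pi_i$ removes part of the signal, and the dither coordinates restore it. As a result, $\hat o_i$ is an unknown multiple of $Dx$ plus noise, and $\pi_i$ is a rough estimate of that multiple.

*Combining.* Suppose that $I$ updates have been made. Put $\hat a_i=\sum_{l=0}^i(\pi_l^2-\sigma^{-2})$. Call $i$ a *jump* if $i=0$ or $\pi_i^2>\hat a_I-\hat a_i$. For a jump, set $\hat\beta_i=\pi_i$. For any other $i$, estimate the multiple from the later responses:
$$\hat\xi_i=\frac{\sum_{l=i+1}^I\pi_l\langle v_i',\hat o_l\rangle}{\hat a_I-\hat a_i},\qquad \hat\beta_i=\hat\xi_i\sqrt{\frac{\hat a_i\hat a_{i-1}}{m}} .$$
The ESE output is
$$\hat Y^t=\sum_rD_r\sum_{i=0}^{I_r}\hat\beta_{r,i}\,\hat o_{r,i}.$$
The receiver stops with an error if an expression is undefined or a block needs more than $T$ updates.

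### C. Gaussian approximation

Let $W_r$ be independent standard vector Brownian motions, independent of $x$. The ideal Gaussian observation with precisions $\alpha=(\alpha_r)$ is
$$Y(\alpha)=\sum_rD_r\big(\alpha_rD_rx+W_r(\alpha_r)\big).$$
One ideal round of decoding and cancellation maps $\alpha$ to
$$\Phi_r(\alpha)=\Big(1+\frac1{n_r}\sum_jE_{jr}\,\psi_{M_j}\Big(\sum_{r'}E_{jr'}\alpha_{r'}\Big)\Big)^{-1}.$$

**Theorem 1.** Assume the following.

1. There are at most $n$ sections, and $\log M_j$ and $\sum_rE_{jr}$ are $O(\log n)$.
2. In each block, $\sum_jE_{jr}\le Pn_r$ and $n_r\ge Q\tau$, and $O(Bn_r)$ sections have $E_{jr}>0$.

Then the $W_r$ and random vectors $\alpha^t$ can be defined jointly with the receiver so that, with probability $1-O(n^{-2})$, for all $r$ and $1\le t\le\sqrt n$,
$$\|\hat Y^t-Y(\alpha^t)\|_\infty\le1,\qquad \alpha_r^t\le1+\frac{\tau}{n_r}, \tag{2}$$
$$\alpha^1_r\ge\frac1{1+P}-\frac{4\tau}{n_r},\qquad \alpha_r^{t+1}\ge\Phi_r(\alpha^t)-\frac{4\tau}{n_r}. \tag{3}$$

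*Proof.* See Appendix A. ∎

## III. Achievable Rates

We may assume $\delta\le1/4$. Put $h=n^{-\delta/(40c_*)}$.

### A. Matching condition

We first work with a continuum of blocks $r\in\mathbb R$. Their sizes follow the probability density
$$N(r)\propto\exp\big(-\sqrt{1+h^2r^2}\big).$$
Fix a smooth even probability density $w$ that is positive on $(-2,2)$ and zero elsewhere, and put $\bar N=w*N$. A section at position $\theta$ spreads its energy over the blocks in proportion to $N(r)w(\theta-r)$.

Suppose that at stage $t\in\mathbb R$ a fraction $v_t(\theta)$ of the energy at $\theta$ is still uncancelled. The precision in block $r$, and the signal-to-noise ratio (SNR) per unit energy at $\theta$, are
$$a_t(r)=\frac1{1+P\,(w*v_t)(r)},\qquad \rho_t(\theta)=\frac{(w*(Na_t))(\theta)}{\bar N(\theta)} .$$
A section of $L$ nats will receive energy about $2Le^{\lambda(\theta)+\zeta}$, where $\zeta$ is random. The next lemma chooses $\lambda$ so that the DECs reproduce $v_t$ along the whole path.

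**Lemma 2.** There is a random variable $\zeta$, depending only on $P$, with a continuous density compactly supported in $(0,\infty)$ and the following property. Let $\omega>0$ be small in terms of $P$. Let $f$ be any nonincreasing function equal to $1$ on $[0,e^{-\omega})$ and to $0$ on $[e^\omega,\infty)$. Then there are functions $\lambda$ and $v_t$ such that
$$\Big|v_t(\theta)-\mathbb E f\big(e^{\lambda(\theta)+\zeta}\rho_t(\theta)\big)\Big|\le n^{-2}\qquad\text{for all }t,\theta. \tag{4}$$
Moreover, $v_t(\theta)=0$ for $\theta\le t-1$ and $v_t(\theta)=1$ for $\theta\ge t+1$. Uniformly in $f$, we have $|\lambda|\le c_P\,\omega$ and $\partial_t\rho_t=O(1)$.

*Proof.* See Appendix B. ∎

### B. Area along the path

Suppose that $\int f\le1+n^{-3}$, as (1) will ensure. The number of nats per unit energy at $\theta$ is $\Gamma(\theta)/2$, where $\Gamma=e^{-\lambda}\,\mathbb Ee^{-\zeta}$. As $t$ runs from $\theta-5$ to $\theta+5$, the SNR $\rho_t(\theta)$ runs from $1/(1+P)$ to $1$. Hence (4) gives
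$$\Gamma(\theta)\int f=\int_0^\infty\mathbb Ef(e^{\lambda(\theta)+\zeta}\rho)\,d\rho\ \ge\ \frac1{1+P}+\int v_t(\theta)\,\partial_t\rho_t(\theta)\,dt-O(n^{-2}).$$
After averaging over $\theta$, the last integrand is an exact derivative:
$$\int\bar N\,v_t\,\partial_t\rho_t\,d\theta=\int N\,(w*v_t)\,\partial_ta_t\,dr=\frac1P\,\frac{d}{dt}\int N\,(\log a_t-a_t)\,dr .$$
This is the path independence of [1]. Each $a_t(r)$ runs from $1/(1+P)$ to $1$, so
$$\int\bar N\,\Gamma\,d\theta\ \ge\ \frac{2C(P)}{P}-O(n^{-2}). \tag{5}$$

### C. Sum rate

To obtain a code, we cut the chain where $nN$ has fallen to $n^{1/2+\delta/2}$. This leaves only $O(h^{-2}\log n)$ blocks at spacing $h$. Termination is cheap because the end blocks are small. Absorbing the errors in (3) is cheap because there are few blocks.

**Theorem 2.** For every $P>0$ there is $c=c(P)$ with the following property. Let $\delta>0$ and $n\ge n_0(P,\delta)$. Let $K$ be arbitrary, and let the powers $P_k\ge c\log n/n$ have sum $P$. Then there is a code in which user $k$ sends at least
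$$(1-n^{-1/2+\delta})\,\frac{P_k}{P}\,nC(P)$$
nats, with error probability $O(n^{-2})$. The receiver of Section II uses at most $\sqrt n$ iterations. Encoding and decoding take at most $n^c$ operations.

*Proof.* See Appendix C. ∎

*Remark.* The condition on $P_k$ is necessary up to the constant. A user needs energy of order $\log n$ to send even one bit with error probability $1/n$. For $K\gg n^{1/2+\delta}$ equal users, the loss per user in Theorem 2 tends to zero nats.

The proof gives a random code with two further properties. Given the messages, all entries of the users' codewords are independent centered Gaussians. If $s_k\in\mathbb R^n$ lists the variances for user $k$, then
$$\Big\|\sum_ks_k\Big\|_\infty\le P,\qquad \|s_k\|_1+\|s_k\|_2\log^2n\le nP_k . \tag{6}$$
By the chi-square tail bound, the second inequality implies that the energy constraints fail with probability $O(n^{-2})$. A user whose codeword is too long sends zero, and we count this as an error. Averaging then yields a deterministic code and receiver.

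### D. Achievable rate region

The dominant face $\mathcal D$ of the capacity region consists of the tuples $R$ with $\sum_{k\in S}R_k\le C(\sum_{k\in S}P_k)$ for all sets $S$, with equality for the full set. Theorem 2 treats the point $R^\circ_k=P_kC(P)/P$. For $\eta\in(0,1]$ put $\mathcal D_\eta=(1-\eta)\mathcal D+\eta R^\circ$.

**Theorem 3.** For every $P>0$ and $\eta\in(0,1]$ there is $c=c(P,\eta)$ with the following property. Let $\delta>0$ and $n\ge n_0(P,\eta,\delta)$. Let $K$ be arbitrary, let the powers $P_k\ge c\log n/n$ have sum $P$, and let $R\in\mathcal D_\eta$. Then there is a code in which user $k$ sends at least $(1-n^{-1/2+\delta})\,nR_k$ nats, with error probability at most $1/n$. It uses at most $c\sqrt n$ iterations and $n^c$ operations.

*Proof.* Let $J=\lceil2(1+P)^2/\eta\rceil$. Let $C_J$ be the piecewise linear interpolant of $C$ at the points $\ell P/J$, with slopes $\varsigma_1,\dots,\varsigma_J$. The bounds $-\frac12\le C''\le-\frac1{2(1+P)^2}$ on $[0,P]$ give
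$$C(x)-C_J(x)\le\frac{x(P-x)}{4J}\le\frac\eta2\Big(C(x)-\frac xPC(P)\Big).$$
Thus $\mathcal D_{\eta/2}$ lies in the base polytope of the submodular function $S\mapsto C_J(\sum_{k\in S}P_k)$.

By the greedy description of such polytopes [22], each vertex is obtained by laying the users' powers side by side in $[0,P]$ in some order. Each user's rate is the increment of $C_J$ over its interval. By convexity, every point of $\mathcal D_{\eta/2}$ therefore has the form
$$R_k=\sum_\ell p_{k\ell}\,\varsigma_\ell,\qquad p_{k\ell}\ge0,\qquad\sum_\ell p_{k\ell}=P_k,\qquad\sum_kp_{k\ell}=P/J .$$
The point $R^\circ$ has this form with $p_{k\ell}=P_k/J$. Since $\mathcal D_\eta\subset(1-\frac\eta2)\mathcal D_{\eta/2}+\frac\eta2R^\circ$, the given $R$ has this form with all $p_{k\ell}\ge\eta P_k/(2J)$.

Superimpose $J$ independent random codes from Theorem 2. Layer $\ell$ has powers $p_{k\ell}$ and is scaled for noise variance $1+(\ell-1)P/J$. Its sum capacity is $\varsigma_\ell P/J$, so the rates are as claimed.

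Decode and subtract the layers in the order $J,\dots,1$. By (6), the lower layers act as independent Gaussian noise of at most the design variance. The receiver adds noise to reach that variance exactly. The second inequality in (6) is preserved under superposition, by the triangle inequality. The total error probability is $O(n^{-2})$. ∎

*Remark.* The number of layers does not depend on $K$. If $K$, the powers and $R$ are fixed, one can interpolate at all subset sums of the powers instead. The margin $\eta$ is then unnecessary.

### E. Converse

**Theorem 4.** For every $K$ and all powers with sum $P$, a code with error probability at most $1/n$ has backoff at least $c_P\sqrt{n\log n}$ for $n\ge n_0(P)$, where $c_P>0$.

*Proof.* Let $u^2=(\log n)/(8n)$, and use the same code with noise variance $1/(1-u)$. Under the original noise, the fourth moment of the likelihood ratio is
$$\big((1-u)^2/\sqrt{1-4u}\big)^n\le e^{4nu^2}.$$
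By Hölder's inequality, the new error probability is at most $n^{-3/4}e^{nu^2}=n^{-5/8}$. The sum of the independent codewords has total variance at most $nP$. Fano's inequality therefore bounds the payload by
$$\frac{nC((1-u)P)+\log2}{1-n^{-5/8}}\le nC(P)-c_P\sqrt{n\log n}.\qquad∎$$

Applied to each slot, Theorem 4 shows that time division among $K$ equal users has backoff at least of order $\sqrt{Kn}$, even with optimal single-user codes.

## IV. Conclusion

Finite-length losses need not accumulate across users under iterative detection. For every $K$ up to order $n/\log n$, the optimal backoff is $n^{1/2+o(1)}$, and a polynomial-time soft cancellation receiver attains it.

The result concerns exponents and is not a practical design. The sections have polynomial size, with a large degree depending on $P$ and $\eta$. We have not removed the factor $n^\delta$, nor the margin $\eta$ when $K$ grows.

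## Appendix A: Proof of Theorem 1

Write $X\lesssim X'$ if $X\le(B\log n)^{c}X'$ for an absolute constant $c$ that does not depend on $c_*$. We take $c_*$ much larger than all such $c$. "With high probability" means with failure probability smaller than any fixed power of $n$. We take union bounds over polynomially many indices and coordinates without comment.

We use the following bound repeatedly.

**(M)** Let $X_l$ be at most $n$ vectors, each centered Gaussian given the past, with polynomially bounded variances. With high probability,
$$\Big\|\sum_l X_l\Big\|\lesssim\Big(\sum_l\mathbb E\big[\|X_l\|^2\mid\text{past}\big]\Big)^{1/2}+n^{-10}.$$

To prove (M), truncate each $X_l$ symmetrically at $\log n$ times its conditional root-mean-square norm. For each dyadic $V$, stop before the total variance exceeds $V$. Then apply Bernstein's inequality for martingales in Hilbert space [23]. If the increments have norm at most $a$ and total conditional variance at most $V$, that inequality says the norm of the sum exceeds $u$ with probability at most $2\exp(-u^2/(2V+2au/3))$.

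In each block we have
$$T\lesssim m/\tau\le\sqrt m,\qquad \sigma^2\le m,\qquad \tau\sigma^2\ge Q^3m. \tag{7}$$

### 1) Law of the responses

Condition on $x$. Put
$$G=[\sqrt m\tilde A,\;z],\qquad \chi_i=(\Pi_i\tilde x/\sqrt m,\;1),\qquad \varphi_i=\|\chi_i\|^2,\qquad \xi_i=\langle\tilde x,v_i\rangle .$$
Then $G$ is a standard Gaussian matrix and $\tilde y=G\chi_0$. Also $1\le\varphi_i\le2+P$ and $\varphi_{i-1}-\varphi_i=\xi_i^2/m$.

Reveal $G\chi_0,\ G^{\mathsf T}u_0,\ Gv_1,\ G^{\mathsf T}u_1,\dots$ in this order, padding each $v_i$ with a zero. Each direction is determined by what was revealed earlier in this and the other blocks. By rotation invariance, the part of $G$ orthogonal on both sides to the directions already used remains standard Gaussian [18].

Before $Gv_i$ is revealed, the used subspace on the right is spanned by $\chi_{i-1},v_1,\dots,v_{i-1}$. The matrix $G$ maps it into the span of $u_0,\dots,u_{i-1}$. The squared distance of $v_i$ from this subspace is $1-\xi_i^2/(m\varphi_{i-1})=\varphi_i/\varphi_{i-1}$. Hence
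$$\langle u_i,Gv_i\rangle=-\nu_i\sqrt{m\varphi_i/\varphi_{i-1}},$$
where $m\nu_i^2$ is chi-square with $m-i$ degrees of freedom. Since $\chi_i=\chi_{i-1}-\xi_iv_i/\sqrt m$, we get $\langle u_i,G\chi_i\rangle=\xi_i\nu_i\sqrt{\varphi_i/\varphi_{i-1}}$. Similarly, $\langle u_0,G\chi_0\rangle=\nu_0\sqrt{m\varphi_0}$.

On the complement of $\chi_i,v_1,\dots,v_i$, the vector $G^{\mathsf T}u_i$ is the projection of a fresh standard Gaussian vector $\bar g_i$. Let $g_i$ be $\bar g_i$ without its last coordinate. It follows that $o_i=\Pi_io_i^*$, where
$$o_i^*=\beta_i\tilde x+g_i-\gamma_i\Pi_i\tilde x,\qquad \gamma_i=\frac{\langle\chi_i,\bar g_i\rangle}{\sqrt m\,\varphi_i},\qquad\beta_i=\nu_i\bar\beta_i,$$
with $\bar\beta_0=\varphi_0^{-1/2}$ and $\bar\beta_i=\xi_i/\sqrt{m\varphi_i\varphi_{i-1}}$. The sum $\sum_{l\le i}\bar\beta_l^2$ telescopes to $1/\varphi_i$.

With high probability, $|\nu_i-1|$ and $|\gamma_i|$ are $\lesssim m^{-1/2}$. Define the precision of the block after $I$ updates as
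$$\alpha=\sum_{i\le I}\beta_i^2,\qquad\text{so that}\qquad|\alpha-1/\varphi_I|\lesssim m^{-1/2}. \tag{8}$$
The number $\beta_i$ is determined before $\bar g_i$ is drawn. By the strong Markov property, we may therefore generate the $g'_i$ from the Brownian motions so that $\sum_{i\le I}\beta_ig_i'=W(\alpha)$.

The linear map taking $o_i$ to $\hat o_i$ annihilates $q_1,\dots,q_i$. Hence, with $p_i=g_i^{(0)}$,
$$\hat o_i=(\beta_i-\gamma_i)Dx+g_i'-d_i,\qquad d_i=\frac1\sigma\sum_{l=1}^ig_i^{(l)}\Delta_l,\qquad \pi_i=\beta_i-\gamma_i+\frac{p_i}\sigma. \tag{9}$$

### 2) An orthogonality property

Let $b_i$ be $\beta_i$ rounded to a sufficiently fine grid of spacing $n^{-O(1)}$. Define the reference estimate at iteration $t$ by
$$\bar x^t=\operatorname{dec}\Big(\sum_rD_r\sum_{i\le I_r}b_{r,i}\,(o^*_{r,i})'\Big).$$
Let $\mathcal S^t$ be the span of $D\hat x^1,\dots,D\hat x^t,D\bar x^t$. We claim that, with high probability, in every block and for all $t\le\sqrt n$,
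$$\|\operatorname{proj}_{\mathcal S^t}D(x-\bar x^t)\|^2\lesssim\sqrt n. \tag{10}$$

Fix an array $b$. Consider the experiment $\mathbb Q_b$ in which the $o^*_{r,i}$ are independent $\mathcal N(b_{r,i}\tilde x_r,I)$ vectors given $x$. The receiver's estimates are functions of the responses $\Pi_io_i^*$, so the receiver can be run under $\mathbb Q_b$.

Fix $t$ and numbers $(I_r)$, and condition on the $o^*_{r,i}$ with $i\le I_r$. This determines whether $(I_r)$ are the update counts at iteration $t$. If they are, it determines $\mathcal S^t$, and the sections are conditionally independent with mean $\bar x^t$. Apply Hoeffding's inequality on a $\frac12$-net of the unit sphere of $\mathcal S^t$. The left side of (10) then exceeds $u$ with conditional probability at most $5^{t+1}e^{-\Omega(u/\log n)}$.

In the real experiment, given the past and $\beta_i$, the vector $o_i^*$ is Gaussian with mean $\beta_i\tilde x$ and covariance $I-\Pi_i\tilde x\tilde x^{\mathsf T}\Pi_i/(m\varphi_i)$. This covariance is at most $I$ and has determinant $1/\varphi_i$. With high probability all $|\beta_i|\le2$ and all $\|o_i^*\|\le n^{O(1)}$. On this range, when $\beta_i$ rounds to $b_i$, the density of $o_i^*$ is at most $2\sqrt{2+P}$ times its density under $\mathbb Q_b$.

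There are $\lesssim\sqrt n$ responses in all. So the product of the density ratios, the number of arrays $b$, and the number of choices of $(I_r)$ are each at most $e^{H}$ with $H\lesssim\sqrt n$. A union bound proves (10).

### 3) The induction hypothesis

We work on the event that all high-probability bounds hold. We prove by induction on $t$ that, in every block and for all $\mu\in\mathcal S^t$,
$$\tfrac12\|D\hat x^t-\mu\|^2-\sigma^2\ \le\ \|Dx-\mu\|^2-\|D(x-\hat x^t)\|^2\ \le\ 2\|D\hat x^t-\mu\|^2+\sigma^2. \tag{11}$$

Assume (11) for the iterations before $t$, in which the block made $I$ updates. Put $\mathcal E_i=\|Dx-\mu_i\|^2$. Apply (11) at the iteration of update $i$. For $p<i$ it gives
$$\mathcal E_{i-1}-\mathcal E_i\ge\tau/3,\qquad\|\mu_i-\mu_p\|^2\le3(\mathcal E_p-\mathcal E_i),\qquad\|\Pi_i\tilde x\|^2\ge\mathcal E_i-\sigma^2 . \tag{12}$$
Since $\mathcal E_0\le Pm$, the limit of $T$ updates is never exceeded.

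The vector $\mu_i$ is a sum of at most $1+\log_2T$ of the $\Delta_l$ with $l\le i$. The corresponding sum of the $q_l$ shows that
$$\|\Pi_i(\mu_i,0,0)\|\lesssim\sigma,\qquad\big|\|\Pi_i\tilde x\|^2-\mathcal E_i\big|\lesssim\sigma^2=\tau/Q. \tag{13}$$
Consequently $\xi_l^2=(1+o(1))(\mathcal E_{l-1}-\mathcal E_l)$. Therefore, up to constant factors,
$$\Sigma_i:=\sum_{l=i+1}^I\beta_l^2\ \asymp\ \frac{\mathcal E_i-\mathcal E_I}m\ \ge\ \frac{(I-i)\tau}{3m}. \tag{14}$$
Every index lies in at most $1+\log_2T$ of the intervals $(l^-,l]$. So (12) also gives
$$\sum_l\|\Delta_l\|^2\lesssim m. \tag{15}$$

### 4) Accuracy of the weights

We show that
$$\|\hat\beta-\beta\|_2\lesssim1/\sigma. \tag{16}$$

By (9), $|\pi_l-\beta_l|\lesssim1/\sigma$. By (7) and (14), for $l\ge1$ both $\pi_l^2$ and $\pi_l^2-\sigma^{-2}$ equal $(1+o(1))\beta_l^2$. Hence a jump $i\ge1$ has $\Sigma_{i-1}\ge\frac32\Sigma_i$, and any other $i$ has $\Sigma_{i-1}\le3\Sigma_i$. There are thus $O(\log n)$ jumps, and their contribution satisfies (16).

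Next, expand
$$\hat a_i-\sum_{l\le i}\beta_l^2=\sum_{l\le i}\Big[2\beta_l(\pi_l-\beta_l)+\frac{p_l^2-1}{\sigma^2}-\frac{2\gamma_lp_l}\sigma+\gamma_l^2\Big].$$
The four sums are $\lesssim1/\sigma$ (by (M)), $\sqrt T/\sigma^2$, $T/(\sigma\sqrt m)$ and $T/m$, respectively. By (7) and (8),
$$|\hat a_i-1/\varphi_i|\lesssim1/\sigma. \tag{17}$$

Now let $i$ not be a jump. For $l>i$ put $Z_{il}=\langle v_i',g_l'-d_l\rangle$. Given the past and $p_l$, this is a centered Gaussian with variance at most
$$\kappa_i^2=1+\sigma^{-2}\sum_{l\le I}\langle v_i',\Delta_l\rangle^2.$$
By (9),
$$(\hat a_I-\hat a_i)(\hat\xi_i-\xi_i)=\sum_{l>i}\pi_lZ_{il}-\frac{\xi_i}\sigma\sum_{l>i}\Big[(\beta_l-\gamma_l)p_l+\frac{p_l^2-1}\sigma\Big].$$
From (7) and (14) we have $(I-i)/\sigma^2\lesssim\Sigma_i$ and $(I-i)^2/m\lesssim\Sigma_i$. Bound the terms containing $\gamma_l$ by their absolute values, the sum of $p_l^2-1$ by the chi-square bound, and the rest by (M). The right side is then $\lesssim(\kappa_i+|\xi_i|/\sigma)\sqrt{\Sigma_i}$ in absolute value. Therefore
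$$(\hat\xi_i-\xi_i)^2\lesssim\frac{\kappa_i^2+\xi_i^2/\sigma^2}{\Sigma_{i-1}}. \tag{18}$$

To sum (18), we show that for every $p$,
$$\sum_{i>p}\big(\kappa_i^2+\xi_i^2/\sigma^2\big)\lesssim m\Sigma_p/\sigma^2 . \tag{19}$$
The terms $\xi_i^2$ are covered by (14). Since $\langle v_i',\Delta_l\rangle=\langle v_i,q_l\rangle-\sigma v_i^{(l)}$, Bessel's inequality gives
$$\sum_{i>p}\kappa_i^2\le3(I-p)+2\sigma^{-2}\sum_{l>p}\|\Pi_pq_l\|^2 .$$
By (12) and (13),
$$\|\Pi_pq_l\|^2\lesssim\|\mu_l-\mu_{\max(p,l^-)}\|^2+\sigma^2\lesssim\mathcal E_{\max(p,l^-)}-\mathcal E_l.$$
As in (15), these terms sum to $\lesssim\mathcal E_p-\mathcal E_I$. Together with (14), this proves (19).

Group the indices $i$ by the dyadic range of $\Sigma_{i-1}$. There are $O(\log n)$ groups. By (18) and (19), each contributes $\lesssim m/\sigma^2$ to $\sum(\hat\xi_i-\xi_i)^2$. Combining this with (17), $\sum\xi_i^2=O(m)$ and $\|\beta-\bar\beta\|_2\lesssim m^{-1/2}$ proves (16).

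### 5) Closing the induction

By (9), $\hat Y^t-Y(\alpha^t)=\sum_rD_r\Xi_r$, where in each block
$$\Xi=\Big(\sum_i\hat\beta_i(\beta_i-\gamma_i)-\alpha\Big)Dx+\sum_i(\hat\beta_i-\beta_i)g_i'-\sum_i\beta_id_i-\sum_i(\hat\beta_i-\beta_i)d_i .$$
Define $\|a\|_*^2=\sum_j\|a_j\|_\infty^2$, where $a_j$ is section $j$ of $a$. Then $\|a\|_*\le\|a\|_2$ and $\|\operatorname{dec}(a)-\operatorname{dec}(\tilde a)\|_2\le2\|a-\tilde a\|_*$.

Restrict $\Xi$ to the sections present in the block. Each of its four terms has $\|\cdot\|_*\lesssim\sqrt m/\sigma$:

- The coefficient of $Dx$ is $\lesssim1/\sigma$, by (16) and $\|\gamma\|_2^2\lesssim T/m$.
- Select one coordinate in each section. The selected entries of the $g_i'$ form a Gaussian matrix with $O(Bm)$ rows and at most $T+1$ columns. Its operator norm is $\lesssim\sqrt m$ simultaneously for all $e^{O(Bm\log n)}$ selections. Now use (16).
- The third term is bounded by (M) and (15).
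- By (15), $\|d_i\|\lesssim\sqrt m/\sigma$. Cauchy–Schwarz bounds the last term by $\lesssim\sqrt{Tm}/\sigma^2$.

For a single coordinate, $g_i'$ has variance $1$ and $d_i$ has conditional variance $\lesssim T/\sigma^2$. Hence (M), Cauchy–Schwarz and (16) give
$$\|\Xi\|_\infty\lesssim\sqrt T/\sigma+T/\sigma^2\lesssim Q^{-3/2}.$$
This proves the first part of (2).

The argument of $\operatorname{dec}$ in $\bar x^t$ differs from $Y(\alpha^t)$ by a rounding error and by the sums $D\sum_i\beta_i\gamma_i(\Pi_i\tilde x)'$. These have norm $\lesssim1$ by (M). Thus
$$\|\bar x^t-\operatorname{dec}Y(\alpha^t)\|\lesssim1,\qquad\|\hat x^t-\bar x^t\|^2\lesssim n/\sigma^2\le\sqrt n. \tag{20}$$
With (10), this gives $\|\operatorname{proj}_{\mathcal S^t}D(x-\hat x^t)\|^2\lesssim\sqrt n$, so this quantity is at most $\sigma^2/2$. For $\mu\in\mathcal S^t$, the middle of (11) equals
$$\|D\hat x^t-\mu\|^2+2\big\langle\operatorname{proj}_{\mathcal S^t}D(x-\hat x^t),\,D\hat x^t-\mu\big\rangle ,$$
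and (11) follows at iteration $t$. The hypothesis has the same constants at every iteration, so errors do not compound.

### 6) The transfer function

For fixed $\alpha$, the quantity $\|D_r(x-\operatorname{dec}Y(\alpha))\|^2$ is a sum of at most $n$ independent terms of size $O(\log n)$. Its mean is $n_r(1/\Phi_r(\alpha)-1)$. Apply Hoeffding's inequality on a grid of $n^{O(B)}$ points, and use the Brownian modulus of continuity between grid points. The deviation from the mean is then $\lesssim\sqrt n$ simultaneously for all $\alpha\in[0,2]^B$.

Now (20), and (11) with $\mu=D_r\bar x^t$, give
$$\|D_r(x-\hat x^t)\|^2\le n_r(1/\Phi_r(\alpha^t)-1)+2\sigma^2 .$$
After the possible update at iteration $t$, we have $\|D_r\hat x^t-\mu_I\|^2<\tau$. So (11) and (13) give $\varphi_I\le1/\Phi_r(\alpha^t)+3\tau/n_r$, and (8) gives the second part of (3). The remaining bounds in (2) and (3) follow from (8), $\varphi_I\ge1$ and $\varphi_0\le1+P+\sigma^2/n_r$. ∎

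## Appendix B: Proof of Lemma 2

*A front for constant block size.* Fix a smooth $V_0$ that equals $0$ on $(-\infty,-\frac12]$, equals $1$ on $[\frac12,\infty)$, and has $V_0'>0$ in between. For a profile $V$ and a function $g$, put
$$\mathcal X[V,g](s)=\log\frac{\int w(s-u)\,e^{g(u)}\,\big(1+P(w*V)(u)\big)^{-1}du}{\int w(s-u)\,e^{g(u)}\,du}.$$
The function $X_0=\mathcal X[V_0,0]$ is smooth and nonincreasing. Both $X_0$ and $X_0'$ are negative on $[-1,1]$.

Define a smooth $F_0$ by $F_0(X_0(s))=V_0(s)$, extended by constants. Define $\zeta$ by $\mathbb P(\zeta<-x)=F_0(x)$. The function $F(x)=\mathbb Ef(e^{x+\zeta})$ is an average of translates of $F_0$ by at most $\omega$. So each of its derivatives is bounded uniformly in $f$ and is within $O(\omega)$ of the same derivative of $F_0$.

*Perturbing the front.* Given parameters $g\in C[-3,3]$ and $\ell\in C[-1,1]$, consider the following equations for $(X,\mu)\in C[-1,1]\times\mathbb R$:
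$$X=\mathcal X[V,g]\ \text{ on }[-1,1],\qquad X(0)=X_0(0). \tag{21}$$
Here $V=F(X+\ell+\mu)$ on $[-1,1]$, with $V=0$ to the left and $V=1$ to the right. The equations are smooth in all variables. For $F=F_0$ and $g=\ell=0$, the pair $(X_0,0)$ is a solution.

The linearization at this solution is
$$(U,\mu)\mapsto\big(U-\mathcal LU-\mu\mathcal L1,\ U(0)\big).$$
Here $\mathcal L$ is a compact integral operator with kernel
$$e^{-X_0(s)}\,|F_0'(X_0(s'))|\int\frac{P\,w(s-u)\,w(u-s')}{(1+P(w*V_0)(u))^2}\,du .$$
The kernel is nonnegative, and it is positive for $|s'|<\frac12$. Translation invariance gives $\mathcal LX_0'=X_0'$.

Suppose that $(U,\mu)$ is mapped to zero. Evaluating at a maximum of $U/|X_0'|$ gives $\mu\ge0$, and evaluating at a minimum gives $\mu\le0$. Positivity of the kernel then forces $U/|X_0'|$ to be constant. Since $U(0)=0$, we get $U=0$. By the Fredholm alternative, the linearization is invertible.

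The implicit function theorem now applies uniformly in $f$, for small $\omega$ and for $(g,\ell)$ in a fixed ball around zero. It gives a solution of (21) within $O(\omega+\|g\|+\|\ell\|)$ of $(X_0,0)$. The solution is smooth in $(g,\ell)$, and each of its derivatives is bounded uniformly in $f$. Write $\mu(g,\ell)$ for its second component.

*Choosing $\lambda$.* Let $\Psi(z)=-\sqrt{1+z^2}$. Put
$$g_z(u)=\Psi(z+hu)-\Psi(z),\qquad \ell_z[\Lambda](s)=\Lambda(z+hs)-\Lambda(z).$$
Define $\Lambda_0=0$ and $\Lambda_{i+1}(z)=\mu(g_z,\ell_z[\Lambda_i])$.

The $j$th derivative of $\ell_z[\Lambda]$ in $z$ has norm at most $h\|\Lambda\|_{C^{j+1}}$. By the chain rule, for fixed $i$ and $j$,
$$\|\Lambda_i\|_{C^j}=O(1),\qquad\|\Lambda_{i+1}-\Lambda_i\|_{C^j}=O(h)\,\|\Lambda_i-\Lambda_{i-1}\|_{C^{j+1}} .$$
Hence $\|\Lambda_{i+1}-\Lambda_i\|_\infty=O(h^i)$. Fix $i$ with $h^i\le n^{-3}$, and put $\lambda(\theta)=\Lambda_i(h\theta)$.

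Let $v_t(t+s)=V(s)$, where $V$ comes from the solution of (21) with parameters $g_{ht}$ and $\ell_{ht}[\Lambda_i]$. For $|s|\le1$,
$$X(s)+\ell(s)+\mu=\log\rho_t(t+s)+\lambda(t+s)+O(n^{-3}),$$
which gives (4).

For $|s|>1$, we have $\log\rho_t(t+s)+\lambda(t+s)=X_0(s)+O(\omega)$ uniformly. The value $X_0(s)$ stays a fixed distance from the support of $F_0'$. So the two terms in (4) are both $0$ or both $1$. Finally, $V$ has a bounded derivative in $t$, and $w$ is smooth, so $\partial_t\rho_t=O(1)$. ∎

## Appendix C: Proof of Theorem 2

The design needs sections of unequal energy, while each user has its own energy constraint. The following form of complete mixability [24] reconciles the two.

**Lemma 3.** Let a probability law be supported in an interval of length $d$, and let it dominate $\vartheta>0$ times the uniform law on $[0,1]$. For every $G\ge G_0(d,\vartheta)$ there is a random $G$-tuple with constant sum whose marginals average to this law.

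*Proof.* Take an integer $a\ge d+1$, and put $G'=G-2-4a$. For large $G$, the given law is a mixture of the uniform law, with weight $(2+4a)/G$, and a law with some quantile function $q$. Let $U,U'$ be independent and uniform on $[0,1]$.

First take the values $q((i-1+U)/G')$ for $1\le i\le G'$. Their sum differs from its mean by some $Z_1$ with $|Z_1|\le d$.

Next take $U'$ and the fractional part of $-Z_1-U'$. Both are uniform. The total deviation is now an integer $Z_2$ with mean zero and $|Z_2|\le a$.

Finally take $a-Z_2$ pairs uniform on $[\frac12,1]$ with sum $\frac32$, and $a+Z_2$ pairs uniform on $[0,\frac12]$ with sum $\frac12$. These cancel $Z_2$. Their average marginal is uniform because $\mathbb EZ_2=0$. ∎

### 1) Construction

Fix a small $\omega$ such that Lemma 2 applies and $\lambda+\zeta\ge\omega$. Choose $c_1\ge1$ so that the errors in Lemma 1 are at most $n^{-3}$ when $\log M\ge c_1\log n$. Let $G$ be a large constant depending on $P$.

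User $k$ has $S_k$ sections of size $M_k$, where
$$\mathcal B_k=\big(1-\tfrac12n^{-1/2+\delta}\big)\frac{P_k}PnC(P),\qquad S_k=G\Big\lfloor\frac{\mathcal B_k}{2Gc_1\log n}\Big\rfloor,\qquad M_k=\lfloor e^{\mathcal B_k/S_k}\rfloor .$$
The condition on $P_k$ ensures that $S_k\ge G$. Then $L_k=\log M_k$ lies in $[c_1\log n,\,4c_1\log n]$, and $(1-1/n)\mathcal B_k\le S_kL_k\le\mathcal B_k$. So the payloads are as claimed, and there are at most $n$ sections.

On $[e^{-\omega},e^\omega)$, let $f(s)$ be the average of $\psi_{M_k}(2L_ks)$ with weights proportional to $S_kL_k$. Put $f=1$ below this interval and $f=0$ above it. By Lemma 1, $f$ is everywhere within $n^{-3}$ of that average. By (1), $\int f\le1+n^{-3}$. Take $\lambda$ and $v_t$ from Lemma 2.

Define $\Theta>0$ by $N(\Theta)=n^{-1/2+\delta/2}$, so that $\Theta=O(h^{-1}\log n)$. Use the blocks $r\in h\mathbb Z$ with $|r|\le\Theta+2$, of lengths $n_r=\lfloor nhN(r)\rfloor$. For $|\theta|\le\Theta$, define the margin $\varepsilon(\theta)=N(\Theta)/N(\theta)$.

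We have $B=O(h^{-2}\log n)$, and the choice of $h$ gives $Q\tau\le hn^{1/2+\delta/4}$. Therefore
$$n_r\ge Q\tau,\qquad n^{-1/2+\delta/2}\le\varepsilon(\theta)\le1,\qquad \tau/n_r=o(\varepsilon(\theta))\ \text{ for }|\theta-r|\le2. \tag{22}$$
Each derivative of $N$ is $O(N)$, and each derivative of $w$ and of $a_t$ in $r$ is bounded. By Poisson summation, the sums over $h\mathbb Z$ used below equal the corresponding integrals up to relative error $O(n^{-2})$. In particular $\sum_rn_r\le n$, since the omitted tails of $N$ have mass much larger than $n^{-2}$.

Give each section a *type* $(\theta,\zeta)$ with law
$$\nu(d\theta,d\zeta)=\mathcal Z^{-1}\,\bar N(\theta)\,e^{-\lambda(\theta)-\zeta-2\varepsilon(\theta)}\,\mathbf 1_{|\theta|\le\Theta}\;d\theta\;\mathbb P(d\zeta).$$
The truncation and the margin reduce the integral in (5) by $O(N(\Theta)h^{-1}\log n)=o(n^{-1/2+\delta})$. Hence the normalizer satisfies
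$$2S_kL_k\le nP_k\mathcal Z . \tag{23}$$
A section $j$ of user $k$ with type $(\theta,\zeta)$ has energies
$$E_{jr}=2L_k\,e^{\lambda(\theta)+\zeta+\varepsilon(\theta)}\,\frac{hN(r)\,w(\theta-r)}{\bar N(\theta)} .$$

Call $e^{\lambda+\zeta+2\varepsilon}$ the *cost* of a type. Its mean under $\nu$ is at most $1/\mathcal Z$. Under $\nu$, the variables $\theta$ and $\zeta$ are independent, and $|\lambda+2\varepsilon|=O(\omega)$ with probability at least $\frac12$. So for small $\omega$, the law of the cost has bounded support and dominates a fixed multiple of the uniform law on a fixed interval. These bounds are uniform in $f$, so $G$ can indeed be fixed in advance.

Apply Lemma 3 after an affine change of scale. Draw each user's types in independent groups of $G$, each group having constant total cost and average marginal $\nu$.

### 2) Energy and load

By (23), $2L_k$ times the total cost of user $k$ is at most $nP_k$. By the triangle inequality,
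$$\|s_k\|_1+\|s_k\|_2\log^2n\le\sum_{j\text{ of user }k}\ \sum_rE_{jr}\big(1+n_r^{-1/2}\log^2n\big).$$
By (22), the last factor is $1+o(\varepsilon(\theta_j))$ whenever $E_{jr}>0$. The spare factor $e^{\varepsilon}$ in the cost absorbs it. This proves the second part of (6).

Put $\psi_j^t=\psi_{M_k}\big(2L_ke^{\lambda(\theta_j)+\zeta_j}\rho_t(\theta_j)\big)$. Averaging over the types and using (4) and (23), we get
$$\mathbb E\sum_jE_{jr}\le nhN(r)\,P\int_{-\Theta}^{\Theta}w(\theta-r)\,e^{-\varepsilon(\theta)}\,d\theta,$$
$$\mathbb E\sum_jE_{jr}\psi_j^t\le nhN(r)\,P\,\big((w*v_t)(r)+2n^{-2}\big).$$
The expected number of sections present in block $r$ is $O(n_r/h)=O(Bn_r)$.

Let $t$ range over the grid that starts at $-\Theta-5$, has spacing $n^{-1/2+\delta/4}$, and ends at its first point beyond $\Theta+5$. This grid has fewer than $\sqrt n$ points. By Hoeffding's inequality over the groups, we can fix the types so that all the quantities above are within $\sigma^2$ of their means.

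By (22), this gives $\sum_jE_{jr}\le Pn_r$. So the first part of (6) and all assumptions of Theorem 1 hold. For every grid point $t$ it also gives
$$\Big(1+\frac1{n_r}\sum_jE_{jr}\psi_j^t\Big)^{-1}\ge a_t(r)-\frac\tau{n_r}. \tag{24}$$

### 3) Decoding

Say that the receiver has reached stage $t$ if its precisions satisfy $\alpha_r\ge a_t(r)-5\tau/n_r$ for all $r$. By (3), it reaches stage $-\Theta-5$ in the first iteration.

Suppose that it has reached stage $t$, and let $t'$ be the next grid point. By (22) and $\partial_t\rho_t=O(1)$, each section has SNR
$$\sum_rE_{jr}\alpha_r\ \ge\ 2L_k\,e^{\lambda+\zeta+\varepsilon}\big(\rho_t(\theta_j)-o(\varepsilon)\big)\ \ge\ 2L_k\,e^{\lambda+\zeta}\rho_{t'}(\theta_j).$$
Since $\psi_M$ is nonincreasing, (3) and (24) show that the next iteration reaches stage $t'$.

At the last grid point, $a_t(r)=1$ for every block. So $|\alpha_r-1|\le5/Q$ for all $r$. The Brownian maximal inequality and (2) then give $\|\hat Y-Y(\mathbf 1)\|_\infty\le2$, except with probability $O(n^{-2})$.

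In $Y(\mathbf 1)$ every section has SNR at least $2L_ke^\omega$. By Lemma 1 and a union bound, all true coordinates lead by $\Omega(\log n)$, except with probability $n^{-2}$. All decisions are therefore correct.

The matrices have at most $n^{4c_1+2}$ entries, so the number of operations is polynomial in $n$, with degree depending only on $P$. ∎
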